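# Periodic semilinear evolution equations with rough data can be solved in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lawson methods, splitting methods and low-regularity integrators need extra derivatives of the solution to reach high order in time. We show that this trade-off is avoidable. For polynomial semilinear systems on the torus $\mathbb T^d$, including the nonlinear Schrödinger (NLS) and Korteweg–de Vries (KdV) equations, an $H^s$ solution can be computed to accuracy $\varepsilon$ in $H^\sigma$ with $O(\varepsilon^{-d/(s-\sigma)})$ operations in total. This is a bounded number of operations per Fourier mode for the whole evolution, and we prove a matching lower bound. For smooth nonlinearities we obtain integrators of every order, at FFT cost per step and without a CFL condition, with an arbitrarily small loss of derivatives.

## 1. Introduction

### 1.1 Previous results

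Let $u'+Au=g(u)$ on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ have a solution in $H^s$, and measure errors in $H^\sigma$. Throughout,
$$\gamma=s-\sigma>0 .$$

Hochbruck and Ostermann [11] expanded $u$ in iterated integrals indexed by trees, with a remainder independent of $A$. They showed that a Lawson method is a quadrature rule for these integrals, and that it has its classical order when certain commutators are bounded. For NLS each order costs two derivatives, as it does for splitting methods [16].

Low-regularity integrators reduce this loss by approximating the oscillatory phases in ways compatible with the FFT. Bruned and Schratz [3] construct such schemes of any order, with a loss that grows with the order. For cubic NLS in one dimension, order one is possible without loss [21], and order three with a loss of two derivatives [17].

The underlying question is how much work a given accuracy requires. Accuracy $\varepsilon$ needs $N^d$ modes, where $N\approx\varepsilon^{-1/\gamma}$. An FFT-based method of order $p$ therefore costs about $\varepsilon^{-d/\gamma-1/p}$. The table lists the resulting exponents of $1/\varepsilon$, up to logarithms and arbitrarily small losses. For [5] it uses the faster implementation given there.

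| Problem | Previous exponent | This paper |
|---|---|---|
| NLS, Lawson or splitting methods [11, 16] | $(d+2)/\gamma$ | $d/\gamma$ |
| Cubic NLS, $\sigma>d/2$, $\gamma=1,2$ [18, 3, 19] | $(d+1)/\gamma$ | $d/\gamma$ |
| Cubic NLS, $d=1$, $\gamma=2$ [17] | $5/6$ | $1/2$ |
| Cubic NLS, $d=1$, $\sigma=0$, $\frac12<s\le1$ [5] | $3/(1+s)$ | $1/s$ |
| Cubic NLS, $d=1$, $\sigma=0$, $0<s\le\frac12$ [5] | $1/s$ (with a small loss) | $1/s$ |
| Cubic NLS, $d=2$, $\sigma=0$, small $s>0$ [13] | $4/s$ | $2/s$ |
| KdV, $\sigma=0$, $0<s\le1$ [15] | $2/s$ | $1/s$ |

The result of Cao, Li, Wu and Yao [5] for $s\le\frac12$ is the only nearly optimal bound we know of. It uses the special resonance structure of the one-dimensional cubic equation.

### 1.2 Results

Put $\langle k\rangle=\max(1,|k|_\infty)$ and $\|v\|_s^2=\sum_k\langle k\rangle^{2s}|\hat v(k)|^2$. We consider
$$u'+Au=B(u,\dots,u),\qquad B(v_1,\dots,v_r)=b(D)\,\Gamma(v_1,\dots,v_r). \tag{1}$$
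Here $u$ takes values in $\mathbb C^\nu$, and $\Gamma:(\mathbb C^\nu)^r\to\mathbb C^\nu$ is $r$-linear with $r\ge2$. The operator $b(D)$ is a Fourier multiplier. The operator $A$ is a diagonal Fourier multiplier whose symbol $a(k)$ has entries with nonnegative real part. We treat three classes.

**(a) General systems.** The symbol $b$ is bounded and $a$ is arbitrary. Set $s_0=s_1=d/2$. This covers every nonlinearity that is polynomial in $u,\bar u$ with coefficients in $H^s$, and so includes rough potentials. To obtain the form (1), append $\bar u$, the coefficients and the constant $1$ as components, and pad each monomial with factors $1$.

**(b) NLS.** The equation is $iu_t+\Delta u=\pm|u|^{r-1}u$ with $r\ge3$ odd, written for the pair $(u,\bar u)$. Set
$$s_0=\max\Big(0,\frac d2-\frac2{r-1}\Big),\qquad s_1=\frac d2-\frac1{r-1}.$$

**(c) KdV.** The equation is $u_t+u_{xxx}=(u^2)_x$ on $\mathbb T$, and all functions have mean zero. (A Galilean transformation removes a nonzero mean.) Set $s_0=-\frac12$.

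Solutions are mild solutions in (a), and the usual Bourgain-space solutions in (b) and (c). We call $(\sigma,s)$ *admissible* in either of two cases:

- **Case I:** $s_0<\sigma<s$.
- **Case II:** the class is (a) or (b), $0\le\sigma\le s_0<s$, and
$$\sigma>s_1-\tfrac d2,\qquad \gamma\,(s_1-s_0)<\tfrac d2\,(s-s_0).\tag{2}$$

We count operations in exact arithmetic. Unit cost is charged for arithmetic, comparisons, exponentials and array access. It is also charged for evaluating a symbol, reading a Fourier coefficient of $u(0)$, and drawing a uniform random number.

**Theorem 1 (linear complexity).** *Let $(\sigma,s)$ be admissible and $T,R>0$. There are a constant $C$ and an algorithm with the following property. For every solution with $\sup_{[0,T]}\|u\|_s\le R$, every $t\in[0,T]$ and every $\varepsilon\in(0,1]$, it computes the coefficients of a trigonometric polynomial $w$ with*
$$\|w-u(t)\|_\sigma\le\varepsilon\qquad\text{in at most } C\varepsilon^{-d/(s-\sigma)}\text{ operations.}$$
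*The number of time steps is independent of $\varepsilon$. In Case I the algorithm is deterministic. In Case II it is randomized, and the error bound holds with probability at least $0.99$. In class (a), $C$ is independent of $A$.*

In class (a), all pairs with $s>d/2$ and $0<\sigma<s$ are admissible. The choice $\sigma=0$, that is, the $L^2$ error, is admissible in the following cases among others:

- KdV, for every $s>0$;
- cubic NLS with $d=1,2$, for every $s>0$;
- cubic NLS with $d=3$, for $s>\frac34$, which includes finite-energy data.

The two NLS statements belong to Case II. For $d=1,2$, a small $\sigma>0$ also gives a deterministic algorithm of cost $O(\varepsilon^{-d/s-\eta})$ for any $\eta>0$.

**Theorem 2 (every order, with arbitrarily small loss).** *Consider $u'+Au=b(D)g(u)$, where $b$ is bounded, $a$ grows polynomially, and $g$ is $C^\infty$ in the real sense, with derivatives evaluable at unit cost. Let $d/2<\sigma<s$ and $\sup_{[0,T]}\|u\|_s\le R$. For every $p$ there is an explicit deterministic method, costing $O(N^d\log N)$ per step, such that*
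$$\max_{nh\le T}\|u_n-u(nh)\|_\sigma\le C\big(h^p+N^{-(s-\sigma)}\big)$$
*for all $h\le h_0$ and all dyadic $N\ge N_0$. If $g$ is a polynomial, the term $h^p$, the factor $\log N$ and the growth condition on $a$ can all be omitted.*

**Theorem 3 (optimality).** *In classes (b) and (c), let $(\sigma,s)$ be admissible and $\varepsilon$ small. Any algorithm that achieves the accuracy of Theorem 1 at time $T$ with probability at least $\frac12$ must read at least $c\,\varepsilon^{-d/(s-\sigma)}$ Fourier coefficients in the worst case, for some $c>0$.*

A better analysis of Lawson methods could not give these results, because of the familiar step-size resonances.

**Proposition 4.** *Consider cubic NLS with $d/2<\sigma<s$, and any consistent explicit Lawson method. Along a sequence $h\to0$, its worst-case $H^\sigma$ error on $[0,T]$, over a small ball of $H^s$, is at least $c\,h^{\gamma/2}$. Thus order $p$ requires $s-\sigma\ge2p$.*

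### 1.3 The idea

We keep the tree expansion of [11] (see also [3, 6]) and split each term into dyadic frequency blocks. For a single tuple of frequencies the time integrals have a closed form, however fast they oscillate. Blocks with few tuples are therefore summed exactly. In Case I all other blocks are negligible. In Case II an intermediate range remains, and it is handled by sampling random times.

Faou, Nobile and Vuillot [8] used hyperbolic-cross truncation to evaluate products of functions. Removing logarithms by tilting the cross is familiar from energy-norm sparse grids [4]. Random time quadrature for NLS appears in [12], and level-dependent sample sizes come from multilevel Monte Carlo [9]. Here these ideas are applied to the entire tree series, with a truncation that also depends on the size of the tree.

## 2. The tree expansion

A tree is either a leaf $\bullet$ or an ordered list $\tau=[\tau_1,\dots,\tau_r]$ of trees. Let $\mathcal T_q$ be the set of trees with $q$ internal vertices. Such a tree has $m=(r-1)q+1$ leaves. It is determined by the sequence of its vertex types in preorder, so $\#\mathcal T_q\le2^{rq+1}$.

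Attach functions $v_1,\dots,v_m$ to the leaves and times $\mathbf t\in\mathbb R^q$ to the internal vertices. With $t_o$ the time at the root, define
$$F_\bullet(t)=e^{-tA}v,\qquad F_\tau(t)=e^{-(t-t_o)A}B\big(F_{\tau_1}(t_o),\dots,F_{\tau_r}(t_o)\big).$$
Let $\Omega_\tau(t)\subset[0,t]^q$ be the set on which no vertex has a later time than its parent. The elementary integral is
$$G_\tau(t;v_1,\dots,v_m)=\int_{\Omega_\tau(t)}F_\tau(t)\,d\mathbf t .$$
Equivalently, $G_\bullet=F_\bullet$ and
$$G_\tau(t)=\int_0^te^{-(t-t')A}B\big(G_{\tau_1}(t'),\dots,G_{\tau_r}(t')\big)\,dt'.$$
Put
$$S_hv=e^{-hA}v+\mathcal N_hv,\qquad \mathcal N_hv=\sum_{q\ge1}\sum_{\tau\in\mathcal T_q}G_\tau(h;v,\dots,v).$$

**Proposition 5.** *Let $\rho>s_0$ and, in classes (a) and (b), let $\kappa>s_1$. There are $K,\theta>0$ such that, for $0<h\le1$, $q\ge1$ and $\tau\in\mathcal T_q$,*
$$\|G_\tau(h)\|_\rho\le(Kh^\theta)^q\prod_l\|v_l\|_\rho .\tag{3}$$
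*If $h^\theta\|v\|_\rho^{r-1}$ is small enough, $S_hv$ is the solution at time $h$ with initial value $v$. In classes (a) and (b), for every leaf $i$,*
$$\|G_\tau(h)\|_0\le(Kh^\theta)^q\,\|v_i\|_0\prod_{l\ne i}\|v_l\|_\rho,\tag{4}$$
$$\Big(h^q\int_{\Omega_\tau(h)}\|F_\tau(h)\|_0^2\,d\mathbf t\Big)^{1/2}\le(Kh^\theta)^q\,\|v_i\|_0\prod_{l\ne i}\|v_l\|_\kappa .\tag{5}$$
*In class (a), $\theta=1$ and $K$ is independent of $A$.*

These estimates follow from standard well-posedness arguments, which we give in Section 7.

## 3. The algorithm

### 3.1 Parameters

We fix numbers
$$\max(\sigma,s_0)<s'<s,\qquad s_0<\rho<s',\qquad 0<\lambda<1,\qquad\mu\ge\lambda$$
such that
$$\mu(s'-\rho)>\gamma.\tag{6}$$
In Case I we also require $\mu=\lambda$ and $\rho<\sigma$. In Case II we also fix $\kappa>s_1$ and $0<d'<d$ such that
$$\gamma-\tfrac{d'}2-(s'-\kappa)\ell<0\qquad\text{for all }\ell\in[\lambda,\mu].\tag{7}$$

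To see that this is possible, put $\mu_0=\gamma/(s-s_0)$. In Case I, $\mu_0<1$. Take $\lambda=\mu\in(\mu_0,1)$, and then take $(s',\rho)$ close to $(s,s_0)$.

In Case II, $\mu_0\ge1$. The two inequalities in (2) say that the affine function $\ell\mapsto\gamma-\frac d2-(s-s_1)\ell$ is negative at $1$ and at $\mu_0$. It is therefore negative on some interval $[\lambda,\mu]$ with $\lambda<1$ and $\mu>\mu_0$. Now take $(s',\rho,\kappa,d')$ close to $(s,s_0,s_1,d)$.

### 3.2 One step

Let $N$ be a power of two. Let $\Pi$ project onto the frequencies $\langle k\rangle\le N$, and let $P_j$ project onto $2^j\le\langle k\rangle<2^{j+1}$.

A *block* is a pair $(\tau,\mathbf j)$ with $\tau\in\mathcal T_q$, $q\ge1$, and $\mathbf j\in\mathbb N_0^m$. Its value is
$$G_{\tau,\mathbf j}=G_\tau(h;P_{j_1}v,\dots,P_{j_m}v).$$
By multilinearity and (3), $\mathcal N_hv$ is the sum of all block values. To each block we attach the integers
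$$J=\max_lj_l,\qquad L=\sum_lj_l-J,\qquad y=\log_2N-c_0q-J .$$
The integer $c_0\ge1$ will be fixed in Section 4, independently of $N$ and $h$.

Each block is treated by one of three rules.

1. **Exact, if $L\le\lambda y$.** Sum the closed-form integrals over all frequency tuples in the block.
2. **Sampled, if $\lambda y<L\le\mu y$.** Average $h^q\,\mathbf 1_{\Omega_\tau(h)}(\mathbf t)\,F_\tau(h)$ over $\lceil2^{d'y}\rceil$ independent uniform points $\mathbf t\in[0,h]^q$.
3. **Dropped, if $L>\mu y$.** Use the value $0$.

Call the result $\widetilde G_{\tau,\mathbf j}$. All blocks with $y<0$ are dropped, so only finitely many are retained. In Case I no block is sampled. The method is
$$u_0=\Pi u(0),\qquad u_{n+1}=\Psi u_n,\qquad \Psi v=\Pi\Big(e^{-hA}v+\sum_{\tau,\mathbf j}\widetilde G_{\tau,\mathbf j}\Big),\tag{8}$$
with fresh random points at each step.

## 4. Cost and error of one step

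In this section, constants written $C^q$ are independent of $q$, $N$, $h$ and $c_0$.

**Lemma 6.** *For every $\eta>0$ there is $C$ such that*
$$\sum_{\tau\in\mathcal T_q}\sum_{\mathbf j}2^{-\eta(|y|+L)}\le C^q .$$

*Proof.* The index $\mathbf j$ is determined by the position of a maximal entry, the integer $y$, and the other $m-1$ entries, whose sum is $L$. The sum is therefore at most $2^{rq+1}\cdot m\cdot2(1-2^{-\eta})^{-m}$. ∎

**Lemma 7.** *A block can be evaluated exactly in $C^q2^{d(J+L)}$ operations. One sample of its integrand can be evaluated in $C^q(1+L)2^{dJ}$ operations.*

*Proof.* A block contains at most $4^{dm}2^{d(J+L)}$ frequency tuples. For the first claim it suffices to treat single modes $v_l=\xi_le^{ik_l\cdot x}$ in $C^q$ operations. We show by induction that
$$G_\tau(t)=e^{i(k_1+\dots+k_m)\cdot x}\sum_z\pi_z(t)e^{-zt},$$
with a list of at most $2^q\nu^m$ exponents $z$, and $\mathbb C^\nu$-valued polynomials $\pi_z$ of degree at most $q$.

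This is clear for a leaf. Applying $B$ to the expressions for the subtrees gives at most $2^{q-1}\nu^m$ terms, of degree at most $q-1$. In a component where $A$ acts by the number $a$,
$$\int_0^te^{-(t-t')a}\pi(t')e^{-zt'}dt'=\tilde\pi(t)e^{-zt}-\tilde\pi(0)e^{-at},\qquad\tilde\pi'+(a-z)\tilde\pi=\pi .$$
The polynomial $\tilde\pi$ is found by back substitution if $z\neq a$, and by integration if $z=a$. The degree rises by at most one, and $\nu$ exponents are added to the list. This completes the induction, and the whole recursion takes $C^q$ operations.

For the second claim, put $\ell=\min(J,L)$ and choose a leaf with $j_i=J$. Split its frequency support into at most $4^d2^{d(J-\ell)}$ cubes of side $2^\ell$. By linearity, the cubes can be treated separately.

All other leaves have $j_l\le\ell$. Hence, for each cube, every intermediate function in the recursion for $F_\tau$ has Fourier support in a known cube of side at most $m2^{\ell+2}$. After shifting frequencies, we compute the products exactly by zero-padded FFTs. This costs $C^q(1+\ell)2^{d\ell}$ per cube. ∎

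**Proposition 8.** *For a suitable $c_0$, evaluating $\Psi v$ takes $O(N^d)$ operations. For every $R'$ there are $h_0,C,\theta>0$ with the following property. If $h\le h_0$, $\alpha\in\{\sigma,s'\}$ and $\|v\|_{s'},\|w\|_{s'}\le R'$, then*
$$\mathbb E\,\|\Psi v-\Pi S_hv\|_\alpha\le Ch^\theta N^{-(s-\alpha)}\|v\|_s,\tag{9}$$
$$\|\mathcal N_hv-\mathcal N_hw\|_\alpha\le Ch^\theta\|v-w\|_\alpha .\tag{10}$$
*In class (a), $\theta=1$.*

*Proof.* We use Proposition 5 at finitely many Sobolev indices and take the smallest $\theta$. Below, $\eta>0$ denotes a small number depending only on the parameters of Section 3.1.

*Cost.* We have $2^{dJ}=N^d2^{-dc_0q}2^{-dy}$. By Lemma 7, a retained block costs at most $C^qN^d2^{-dc_0q}$ times
$$2^{-d(y-L)}\quad\text{if it is exact},\qquad(1+L)2^{-(d-d')y}\quad\text{if it is sampled}.$$
In the first case $L\le\lambda y$ with $\lambda<1$. In the second, $L\le\mu y$ and $d'<d$. Both factors are therefore at most $C2^{-\eta(y+L)}$. By Lemma 6 the total cost is at most
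$$N^d\sum_{q\ge1}\big(C2^{-dc_0}\big)^q .$$
We fix $c_0$ so that $C2^{-dc_0}\le\frac12$.

The bookkeeping fits within the same bound. For each tree, the set of retained $\mathbf j$ is closed under decreasing an entry, so it can be enumerated at cost $C^q$ per element. The results are added into one array indexed by $\langle k\rangle\le N$.

*Size of a block.* The block and its integrand have frequencies $\langle k\rangle\le m2^{J+1}$. In Case I we use $\|\cdot\|_\alpha\le(m2^{J+1})^{\alpha-\rho}\|\cdot\|_\rho$ and (3). In Case II we use $\|\cdot\|_\alpha\le(m2^{J+1})^\alpha\|\cdot\|_0$ and (4), where $i$ is a leaf with $j_i=J$. In both cases we bound one maximal leaf using $\|v\|_s$, and the other leaves using $\|v\|_{s'}\le R'$. This gives
$$\|G_{\tau,\mathbf j}\|_\alpha\le(Ch^\theta)^q\,2^{-(s-\alpha)J-(s'-\rho)L}\|v\|_s .\tag{11}$$

The estimator for a sampled block is unbiased, and its samples are independent elements of a Hilbert space. The same argument with (5) therefore gives
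$$\big(\mathbb E\|\widetilde G_{\tau,\mathbf j}-G_{\tau,\mathbf j}\|_\alpha^2\big)^{1/2}\le(Ch^\theta)^q\,2^{-d'y/2}\,2^{-(s-\alpha)J-(s'-\kappa)L}\|v\|_s .\tag{12}$$

*Summation.* Since $0<s-\alpha\le\gamma$,
$$2^{-(s-\alpha)J}\le N^{-(s-\alpha)}\,2^{\gamma c_0q}\,2^{(s-\alpha)y}.$$
For a dropped block,
$$(s-\alpha)y-(s'-\rho)L\le-\eta(|y|+L).$$
This is immediate if $y<0$. If $y\ge0$, it follows from $y<L/\mu$ and (6). For a sampled block, $y>0$ and $L/y\in[\lambda,\mu]$, so (7) gives
$$(s-\alpha)y-\tfrac{d'}2y-(s'-\kappa)L\le-\eta(y+L).$$
Exact blocks contribute no error. Summing (11) and (12) with Lemma 6, we obtain
$$\mathbb E\|\Psi v-\Pi S_hv\|_\alpha\le N^{-(s-\alpha)}\|v\|_s\sum_{q\ge1}\big(C2^{\gamma c_0}h^\theta\big)^q .$$
Choosing $h_0$ with $C2^{\gamma c_0}h_0^\theta\le\frac12$ proves (9).

*Lipschitz bound.* For each leaf $i$,
$$\|G_\tau(h)\|_\alpha\le(Ch^\theta)^q\|v_i\|_\alpha\prod_{l\ne i}\|v_l\|_{s'}.\tag{13}$$
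If $\alpha>s_0$, this follows from (3). Otherwise we are in Case II, and it follows by interpolating, in the argument $v_i$, between (3) and (4) at the index $s'$. Now write $G_\tau(h;v,\dots,v)-G_\tau(h;w,\dots,w)$ as a sum of $m$ terms, each with one argument $v-w$. Summing over trees gives (10), after decreasing $h_0$ if necessary. ∎

## 5. Global error

### Proof of Theorem 1

Take $R'=R+1$, and let $h_0$ also be small enough that $u(t+h)=S_hu(t)$ for $h\le h_0$. Put $M=\lceil T/h_0\rceil$, $h=t/M$ and $t_n=nh$. For $\alpha\in\{\sigma,s'\}$ define
$$e_n^\alpha=\|u_n-\Pi u(t_n)\|_\alpha .$$
Then $e_0^\alpha=0$. Since $u_n=\Pi u_n$,
$$\|u_n-u(t_n)\|_\alpha\le e_n^\alpha+RN^{-(s-\alpha)},\qquad N^{-(s-\alpha)}\|u_n\|_s\le e_n^\alpha+RN^{-(s-\alpha)}.\tag{14}$$
We decompose the error as
$$u_{n+1}-\Pi u(t_{n+1})=e^{-hA}\big(u_n-\Pi u(t_n)\big)+\Pi\big(\mathcal N_hu_n-\mathcal N_hu(t_n)\big)+\big(\Psi u_n-\Pi S_hu_n\big).$$

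Consider Case I. As long as $e_n^{s'}\le1$, we have $\|u_n\|_{s'}\le R'$. Then (9), (10) and (14) give
$$e_{n+1}^\alpha\le(1+Ch^\theta)e_n^\alpha+Ch^\theta N^{-(s-\alpha)},$$
and hence
$$e_n^\alpha\le\exp(Cnh^\theta)\,N^{-(s-\alpha)}.\tag{15}$$
If $N\ge N_0$, the case $\alpha=s'$ of (15) shows inductively that $e_n^{s'}\le1$ for all $n\le M$. The case $\alpha=\sigma$ then gives
$$\|u_M-u(t)\|_\sigma\le CN^{-\gamma}.$$

In Case II, condition on the previous steps and apply Markov's inequality to (9). For each $n$ and $\alpha$, the local error exceeds $200M$ times the bound in (9) with probability at most $1/(200M)$. With probability at least $0.99$, none of these $2M$ events occurs. The same induction then applies, with a larger $C$.

Finally, take the smallest dyadic $N\ge N_0$ with $CN^{-\gamma}\le\varepsilon$. The total cost is $O(MN^d)=O(\varepsilon^{-d/\gamma})$. ∎

### Proof of Theorem 2

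If $g$ is a polynomial, we are in class (a) and Case I, with $\theta=1$. The bound (15) is then uniform for $h\le h_0$ and $nh\le T$, which proves the last assertion.

For general $g$, fix the Case I parameters. They depend only on $d,\sigma,s$. Suppose $|a(k)|\le C\langle k\rangle^{m_A}$ with $m_A>0$, and put $\varpi=\min(1,(s-s')/m_A)$. Duhamel's formula gives
$$\|u(t)-u(t')\|_{s'}\le C|t-t'|^\varpi .$$
Choose an integer $P$ with $\varpi(P+1)\ge p$.

Let $I_N$ be trigonometric interpolation on the grid with $(2N+1)^d$ points. We use two standard facts, valid for $\varsigma>d/2$:

- $\|f-I_Nf\|_\alpha\le CN^{\alpha-\varsigma}\|f\|_\varsigma$ for $0\le\alpha\le\varsigma$;
- Moser's inequality $\|\phi(f)\|_\varsigma\le C(\|f\|_{L^\infty})(1+\|f\|_\varsigma)$ for smooth $\phi$.

At step $n$, replace $g$ by
$$g_n(x,z)=\sum_{|\beta|\le P}\frac1{\beta!}\,I_N\big[\partial^\beta g(u_n)\big](x)\,\big(z-u_n(x)\big)^\beta,$$
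where the multi-indices refer to $(z,\bar z)$. The coefficients cost $O(N^d\log N)$ operations. Consider
$$w'+Aw=b(D)g_n(\cdot,w),\qquad w(0)=u_n .$$
Appending the coefficient functions as components turns this into a system of class (a). The system is the same for every $n$; only its initial value $V_n$ changes. We define $u_{n+1}$ as the $w$-component of $\Psi V_n$.

Suppose $e_n^{s'}\le1$, and put $E=e_n^\alpha+N^{-(s-\alpha)}+h^p$. The two facts above give $\|V_n\|_{s'}\le C$ and $\|V_n\|_s\le C(1+\|u_n\|_s)$. For small $h_0$, the solution $w$ is therefore bounded in $H^{s'}$ on $[0,h]$. By (9) and (14),
$$\|u_{n+1}-\Pi w(h)\|_\alpha\le ChE .$$

For $0\le t\le h$, write $u=u(t_n+t)$ and $w=w(t)$. Taylor's formula in the algebra $H^\alpha$ gives
$$\|g_n(\cdot,w)-g(u)\|_\alpha\le C\Big(\|w-u\|_\alpha+N^{-(s-\alpha)}(1+\|u_n\|_s)+\|u-u_n\|_\alpha^{P+1}\Big).$$
The middle term is at most $CE$ by (14). So is the last, because $\|u-u_n\|_\alpha\le Ch^\varpi+\|u(t_n)-u_n\|_\alpha$, and the latter norm is both bounded and at most $CE$.

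Gronwall's inequality now gives $\|w-u\|_\alpha\le CE$. The Duhamel integrals of $w$ and $u$ over the step therefore differ by at most $ChE$, and
$$e_{n+1}^\alpha\le e_n^\alpha+ChE .$$
It follows that $e_n^\alpha\le e^{CT}(h^p+N^{-(s-\alpha)})$. The case $\alpha=s'$ closes the induction for $h\le h_0$ and $N\ge N_0$. The case $\alpha=\sigma$, with (14), proves the theorem. ∎

## 6. Lower bounds

### Proof of Theorem 3

Put $M=\lceil T\rceil$ and $h=T/M$. By (3) and (13), on a sufficiently small ball of $H^s$,
$$\|\mathcal N_hv\|_s\le\|v\|_s,\qquad\|\mathcal N_hv-\mathcal N_hw\|_\sigma\le\tfrac12\|v-w\|_\sigma,$$
and the same holds for shorter steps. The group $e^{-tA}$ is unitary. Hence solutions starting in a smaller ball remain bounded by $R$ in $H^s$ on $[0,T]$, and satisfy
$$\|u(T)-\tilde u(T)\|_\sigma\ge2^{-M}\|u(0)-\tilde u(0)\|_\sigma .$$
For a small fixed $\delta$ and every integer $N\ge1$, this ball contains all the functions
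$$v_\omega=\delta N^{-s-d/2}\sum_{k\in[N,2N)^d}\omega_k\cos(k\cdot x),\qquad\omega_k=\pm1 .$$
If two sign vectors differ in at least $N^d/8$ places, their solutions at time $T$ are at least $c_1N^{-\gamma}$ apart in $H^\sigma$. Take the largest $N$ with $c_1N^{-\gamma}>2\varepsilon$.

Suppose an algorithm reads at most $N^d/2$ coefficients, and let $\omega$ be uniformly random. Condition on the algorithm's random choices and on the values it has read. Its output is then fixed, while at least $N^d/2$ signs remain independent and uniform.

The completions for which the output is $\varepsilon$-accurate lie in a Hamming ball of radius $N^d/8$. By Hoeffding's inequality they have probability at most $e^{-N^d/16}$. For small $\varepsilon$, some $v_\omega$ therefore has success probability below $\frac12$. ∎

### Proof of Proposition 4

Let the method have nodes $c_l$ and weights $b_l$, with $\sum b_l=1$. By Dirichlet's approximation theorem there is an integer $M\ge1$ with $|\sum_lb_le^{2\pi iMc_l}|\ge\frac12$. For a large integer $k$, put
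$$h=\pi M/k^2,\qquad t=\lfloor T/h\rfloor h .$$
Give the system for $(u,\bar u)$ the initial value
$$\big(\xi+zk^{-\sigma}e^{ikx_1},\ \xi+zk^{-\sigma}e^{-ikx_1}\big).$$
On a small fixed polydisc of values $(\xi,z)\in\mathbb C^2$, the exact and numerical solutions are holomorphic and bounded in $H^\sigma$, uniformly in $k$. This follows from the algebra property and Gronwall's inequality.

Let $f(\xi,z)$ be $k^\sigma$ times the coefficient of $e^{-ikx_1}$ in the first component of the error at time $t$. Then $f$ is uniformly bounded, $f(\xi,0)=0$, and $f$ has no terms of degree below three. Cauchy's estimates give
$$f=f_0\,\xi^2z+O\big(|\xi|^3|z|+|z|^2\big).$$
The cubic term is the quadrature error for the first Duhamel integral. Since $2k^2h=2\pi M$,
$$|f_0|=\Big|h\sum_{0\le n<t/h}\sum_lb_le^{2ik^2(n+c_l)h}-\int_0^te^{2ik^2t'}dt'\Big|=t\,\Big|\sum_lb_le^{2\pi iMc_l}\Big|\ge\frac T4 .$$
Fix a small $\xi>0$ and take $z=\xi k^{-\gamma}$. Then $\|u(0)\|_s\le2\xi$, and $|f|\ge c\,k^{-\gamma}=c'h^{\gamma/2}$ for large $k$. ∎

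## 7. Proof of Proposition 5

In each class we bound $G_\tau$ in a space in which the Duhamel operator is bounded and solutions are unique. If $h^\theta\|v\|_\rho^{r-1}$ is small, the tree series converges absolutely in that space. By multilinearity its sum satisfies Duhamel's equation, so it is the solution. It remains to prove the bounds.

### Class (a)

For $\rho>d/2$, the space $H^\rho$ is an algebra and embeds in $L^\infty$. Thus
$$\|B(v_1,\dots,v_r)\|_\alpha\le K\|v_i\|_\alpha\prod_{l\ne i}\|v_l\|_\rho,\qquad\alpha\in\{0,\rho\}.$$
The semigroup is contractive, so on $\Omega_\tau(h)$ the integrand satisfies the corresponding bounds with constant $K^q$. Since $|\Omega_\tau(h)|\le h^q$, estimates (3)–(5) follow with $\theta=1$.

### Class (b)

We follow Bourgain's method [1]. Write $\|w\|_{X^{\rho,\beta}}=\|e^{tA}w\|_{H^\beta(\mathbb R;H^\rho)}$. Let $\psi$ be a smooth compactly supported function equal to $1$ on $[-1,1]$. It suffices to prove scalar estimates in which any factor may be conjugated; we write $w^\pm$ for $w$ or $\bar w$.

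Put $e(p)=\max(0,\frac d2-\frac{d+2}p)$ and $p_*=2(d+2)/d$. Let $P_Q$ project onto a frequency cube of side $M\ge1$. For $2\le p<\infty$ and $\eta>0$,
$$\|e^{it\Delta}P_Qf\|_{L^p([0,2\pi]\times\mathbb T^d)}\lesssim M^{e(p)+\eta}\|f\|_0 .\tag{16}$$
For $p\ge p_*$ this is the Strichartz estimate of Bourgain and Demeter [2, Theorem 2.4], combined with Galilean invariance. Hölder's inequality gives it for smaller $p$.

Let $p>2$. By transference [20, Lemma 2.9] and summation over unit time intervals,
$$\|P_Qw\|_{L^p(\mathbb R\times\mathbb T^d)}\lesssim M^{e(p)+\eta}\|w\|_{X^{0,\beta'}}\tag{17}$$
for every $\beta'>\frac12$. Bernstein's inequality and Sobolev embedding in time bound the same norm by $CM^{d/2}\|w\|_{X^{0,1/2-1/p}}$. Interpolate, giving the second bound a small weight. It follows that for every $\eta>0$, (17) also holds with some $\beta'<\frac12$.

We claim that for some $\beta'<\frac12$,
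$$\Big\|\prod_{l=1}^rw_l^\pm\Big\|_{X^{\alpha,-\beta'}}\lesssim\|w_1\|_{X^{\alpha,\beta'}}\prod_{l\ge2}\|w_l\|_{X^{\rho,\beta'}},\qquad\alpha\in\{0,\rho\}.\tag{18}$$
For $\alpha=0$, pair the product with $w_0\in X^{0,\beta'}$. Localize $w_2,\dots,w_r$ to dyadic frequencies $M_2,\dots,M_r$, and let $M$ be their maximum. Split $w_0$ and $w_1$ into cubes of side $M$. Each cube of $w_1$ interacts with boundedly many cubes of $w_0$.

Apply Hölder's inequality with exponent $p_*$ for $w_0,w_1$ and exponent $p=(r-1)(d+2)/2$ for the other factors. We have $e(p_*)=0$ and $e(p)=s_0$. By (17) and Cauchy–Schwarz over the cubes, the localized term is at most a constant times
$$M^{2\eta}\prod_{l\ge2}M_l^{s_0+\eta-\rho}$$
times the product of the norms. This is summable if $3\eta<\rho-s_0$.

The case $\alpha=\rho$ follows from the case $\alpha=0$. Indeed, $\langle\sum\pm k_l\rangle^\rho\lesssim\sum\langle k_l\rangle^\rho$, and the norms depend only on the moduli of the space-time Fourier transforms.

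Now take $\frac12<\beta<1-\beta'$. Then $X^{\alpha,\beta}\subset C(\mathbb R;H^\alpha)$ and $\|\psi(t)e^{it\Delta}v\|_{X^{\alpha,\beta}}\lesssim\|v\|_\alpha$. By [10, Lemma 2.1],
$$\Big\|\psi(t/h)\int_0^te^{i(t-t')\Delta}f\,dt'\Big\|_{X^{\alpha,\beta}}\lesssim h^{1-\beta-\beta'}\|f\|_{X^{\alpha,-\beta'}} .$$
Induction over the tree, using (18) with $\alpha=\rho$, gives (3). Using $\alpha=0$ at the vertices between leaf $i$ and the root gives (4).

For (5) we need
$$\Big\|\prod_{l=1}^r(e^{it\Delta}f_l)^\pm\Big\|_{L^2([0,2\pi];H^\alpha)}\lesssim\|f_1\|_\alpha\prod_{l\ge2}\|f_l\|_\kappa,\qquad\alpha\in\{0,\kappa\}.\tag{19}$$
For $\alpha=0$, decompose as before. The products coming from different cubes of $f_1$ have boundedly overlapping Fourier supports. Apply Hölder's inequality and (16), with exponent $p_*$ for $f_1$ and $p=(r-1)(d+2)$ for the others. Since $e(p)=s_1<\kappa$, the dyadic sums converge. The case $\alpha=\kappa$ follows by distributing the weight as above, using Parseval's identity in space and time; the free waves are $2\pi$-periodic in $t$.

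Because $e^{-tA}$ is a unitary group, we may enlarge $\Omega_\tau(h)$ to $[0,2\pi]^q$. As a function of the root time $t_o$, each $F_{\tau_l}(t_o)$ is a free wave. Its data depend only on the times in $\tau_l$, and these sets of variables are disjoint. Integrate first in $t_o$ using (19), and then apply Fubini's theorem and induction. This proves (5) with $\theta=\frac12$. We take the smaller of the two values of $\theta$.

### Class (c)

We recall the argument of [1, 14, 7], keeping track of the power of $h$. Let $\omega$ be the time frequency and $\Lambda=1+|\omega-k^3|$. Define
$$\|w\|_Y=\|w\|_{X^{\rho,1/2}}+\big\||k|^\rho\hat w\big\|_{\ell^2_kL^1_\omega},\qquad\|f\|_Z=\|f\|_{X^{\rho,-1/2}}+\big\||k|^\rho\Lambda^{-1}\hat f\big\|_{\ell^2_kL^1_\omega}.$$
We use Bourgain's embedding $X^{0,1/3}\subset L^4$ [1]. From [7, Section 7] we use $Y\subset C(\mathbb R;H^\rho)$ and
$$\|\psi(t)e^{-tA}v\|_Y\lesssim\|v\|_\rho,\qquad\Big\|\psi(t)\int_0^te^{-(t-t')A}f\,dt'\Big\|_Y\lesssim\|f\|_Z .$$
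For mean-zero functions we claim
$$\|\partial_x(w_1w_2)\|_Z\lesssim\|w_1\|_{X^{\rho,1/2}}\|w_2\|_{X^{\rho,1/3}}+\|w_1\|_{X^{\rho,1/3}}\|w_2\|_{X^{\rho,1/2}} .\tag{20}$$

Let $k_0=k_1+k_2$, with all three frequencies nonzero, and let $\Lambda_0,\Lambda_1,\Lambda_2$ be the corresponding weights. The identity $k_0^3-k_1^3-k_2^3=3k_0k_1k_2$ gives
$$\Lambda_{\max}\ge|k_0k_1k_2|\ge k_0^2/2 .$$
Put $\hat f_l=|k|^\rho|\hat w_l|$. For $-\frac12<\rho\le0$, the symbol acting on $f_1,f_2$ satisfies
$$|k_0|^{1+\rho}|k_1k_2|^{-\rho}\le|k_0|^{1+2\rho}\Lambda_{\max}^{-\rho}\lesssim\Lambda_{\max}^{1/2}.$$
For $\rho>0$ the symbol is at most $2^\rho$ times the one for $\rho=0$, so we may assume $\rho\le0$.

Where $\Lambda_0$ is largest, both parts of the $Z$ norm are bounded by $C\|f_1f_2\|_{L^2}\le C\|f_1\|_{L^4}\|f_2\|_{L^4}$. For the second part this uses Cauchy–Schwarz in $\omega$ and
$$\int_{\Lambda_0\ge k_0^2/2}\Lambda_0^{-2-2\rho}\,d\omega\lesssim|k_0|^{-2-4\rho}.$$
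Where $\Lambda_1$ is largest, both parts are bounded by a constant times
$$\|(\Lambda^{1/2}f_1)f_2\|_{X^{0,-1/3}}\lesssim\|(\Lambda^{1/2}f_1)f_2\|_{L^{4/3}}\le\|\Lambda^{1/2}f_1\|_{L^2}\|f_2\|_{L^4}.$$
The remaining region is symmetric. The $L^4$ embedding now gives (20).

Finally,
$$\|\psi(t/h)w\|_{X^{\rho,1/3}}\lesssim h^{1/8}\|w\|_Y,\qquad\|\psi(t/h)w\|_{X^{\rho,1/2}}\lesssim\|w\|_Y .$$
The first bound follows from [20, Lemma 2.11]. The second follows from Young's inequality, because the $L^1$ norm of the Fourier transform of $\psi(\cdot/h)$ and the $\dot H^{1/2}$ norm of $\psi(\cdot/h)$ are independent of $h$.

Insert $\psi(t/h)$ in both arguments at each vertex. This does not change $G_\tau$ on $[0,h]$. Induction with (20) then gives (3) with $\theta=\frac18$. ∎

## 8. Scope

By odd or even reflection, Theorem 1 also applies to NLS on a cube with Dirichlet or Neumann conditions, with $H^s$ replaced by the domain of $(1-\Delta)^{s/2}$. General domains are not covered, since we use that a product of Fourier modes is a single mode. We also leave open the pairs with $\sigma\le s_0$ that violate (2).

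The results are asymptotic operation counts. The constants are not optimized and deteriorate as $T$ or $R$ grows, and we make no claim about running times at moderate accuracy. We have not analysed rounding errors. For NLS and KdV, however, the divisors $a-z$ in Lemma 7 are nonzero elements of $i\mathbb Z$, so no small divisors occur.

## References

1. J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, II, *Geom. Funct. Anal.* 3 (1993).
2. J. Bourgain, C. Demeter, The proof of the $\ell^2$ decoupling conjecture, *Ann. of Math.* 182 (2015).
3. Y. Bruned, K. Schratz, Resonance-based schemes for dispersive equations via decorated trees, *Forum Math. Pi* 10 (2022).
4. H.-J. Bungartz, M. Griebel, Sparse grids, *Acta Numer.* 13 (2004).
5. J. Cao, B. Li, Y. Wu, F. Yao, Resonance-preserving frequency-splitting method for the nonlinear Schrödinger equation below $H^1$, arXiv:2612.08771.
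6. M. Christ, Power series solution of a nonlinear Schrödinger equation, *Ann. of Math. Stud.* 163 (2007).
7. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$, *J. Amer. Math. Soc.* 16 (2003).
8. E. Faou, F. Nobile, C. Vuillot, Sparse spectral approximations for computing polynomial functionals, arXiv:1207.3728.
9. M. Giles, Multilevel Monte Carlo methods, *Acta Numer.* 24 (2015).
10. J. Ginibre, Y. Tsutsumi, G. Velo, On the Cauchy problem for the Zakharov system, *J. Funct. Anal.* 151 (1997).
11. M. Hochbruck, A. Ostermann, On the convergence of Lawson methods for semilinear stiff problems, arXiv preprint (2017); published with J. Leibold in *Numer. Math.* 145 (2020).
12. M. Hofmanová, M. Knöller, K. Schratz, Randomized exponential integrators for modulated nonlinear Schrödinger equations, arXiv:1711.01091.
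13. L. Ji, A. Ostermann, F. Rousset, K. Schratz, Low regularity full error estimates for the cubic nonlinear Schrödinger equation, *SIAM J. Numer. Anal.* 62 (2024).
14. C. Kenig, G. Ponce, L. Vega, A bilinear estimate with applications to the KdV equation, *J. Amer. Math. Soc.* 9 (1996).
15. B. Li, Y. Wu, An unfiltered low-regularity integrator for the KdV equation with solutions below $H^1$, *Found. Comput. Math.* 26 (2026).
16. C. Lubich, On splitting methods for Schrödinger–Poisson and cubic nonlinear Schrödinger equations, *Math. Comp.* 77 (2008).
17. S. Luo, B. Wang, Y. Wang, An explicit third-order low-regularity integrator for the cubic nonlinear Schrödinger equation, arXiv:2610.34918.
18. A. Ostermann, K. Schratz, Low regularity exponential-type integrators for semilinear Schrödinger equations, *Found. Comput. Math.* 18 (2018).
19. A. Ostermann, Y. Wu, F. Yao, A second-order low-regularity integrator for the nonlinear Schrödinger equation, *Adv. Contin. Discrete Models* (2022).
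20. T. Tao, *Nonlinear Dispersive Equations: Local and Global Analysis*, CBMS 106, AMS, 2006.
21. Y. Wu, F. Yao, A first-order Fourier integrator for the nonlinear Schrödinger equation on $\mathbb T$ without loss of regularity, arXiv:2010.02672.
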